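# Grafting, earthquakes, and the density of discrete holonomy on a Riemann surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a compact Riemann surface $X$ of genus at least $2$. We show that the holonomy representations of large projective structures on $X$ become equidistributed, up to change of marking, with respect to a probability measure which is defined by bending and does not depend on $X$. In particular, a definite proportion of all projective structures on $X$ have quasifuchsian holonomy, and a definite proportion have indiscrete holonomy. The finiteness of this measure also implies that singly degenerate surface groups form a null set. Hence the boundary of almost every Bers slice has Lebesgue measure zero.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge 2$. An atlas on $S$ with values in $\mathbf{CP}^1$ and Möbius transition maps is called a projective structure. It has an underlying complex structure $X$ and a holonomy representation $\pi_1S\to \mathrm{PSL}(2,\mathbf C)$. The Schwarzian derivative identifies the projective structures on a given $X$ with the space $Q(X)$ of holomorphic quadratic differentials, which has real dimension $d=6g-6$. A basic problem is to describe the set $K(X)\subset Q(X)$ of structures with discrete holonomy group. Its best known part is the Bers slice, a bounded domain around the origin.

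Most of what is known about the rest of $K(X)$ comes from Thurston's description of projective structures by grafting. Goldman [G] classified the structures with Fuchsian holonomy by integral laminations. Tanigawa [T] proved that each such lamination occurs exactly once on each $X$, and deduced that the interior of $K(X)$ has infinitely many components (see also [ST]). Her theorem on the grafting map was extended by Scannell and Wolf [SW] and complemented by Dumas and Wolf [DW]. Dumas [D2] located the Fuchsian points. They are sparse: the ball of radius $T$ has volume of order $T^d$ and contains about $T^{d/2}$ of them.

Computer pictures show a complicated archipelago around these points ([KSWY], [D3]). The way in which holonomies diverge in the character variety is studied in [D4], [B] and [CT]. In the opposite direction, Baba and Gupta [BG] fixed the holonomy and proved that the underlying complex structures are dense in moduli space. As far as we know, it has remained open whether $K(X)$ occupies a positive fraction of $Q(X)$.

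In this paper we determine how the holonomy of a random large point of $Q(X)$ is distributed, up to change of marking (Theorem 3.1). It follows that on *every* $X$ the quasifuchsian structures have lower density at least $\delta_g>0$, and $K(X)$ has upper density at most $\delta_g'<1$. These constants depend only on the genus. It also follows that the holonomy of *any* projective structure on $S$ can be approximated, after changes of marking, by holonomies of structures on this one $X$.

We then prove that the singly degenerate groups form a null set in the character variety (Theorem 4.1). Thus almost every Bers slice has boundary of measure zero. We do not settle the same question for doubly degenerate groups. Their measure is exactly $\delta_g'-\delta_g$.

The mechanism is as follows. A large point $q\in Q(X)$ is obtained by bending a hyperbolic surface along a very long lamination, and the holonomy sees the bending angles only modulo $2\pi$. We show that rotating $q$ moves the hyperbolic surface by an earthquake, while stretching $q$ leaves it almost fixed and increases the bending. Mirzakhani's ergodic theorem then governs the surface, and Kronecker's theorem governs the angles.

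Section 2 collects the facts we need about bending and earthquakes. Equidistribution is proved in section 3, and degenerate groups are treated in section 4.

## 2. Grafting, earthquakes and bending cocycles

### 2.1. Thurston's coordinates on a fiber

Write $T_g$ for the Teichmüller space, $\mathrm{Mod}$ for the mapping class group and $\mathcal{ML}$ for the space of measured laminations. We regard $\mathcal{ML}$ as a subset of the space of geodesic currents, with intersection form $i$. Each $Y\in T_g$ has a Liouville current $L_Y$, and $i(L_Y,\cdot)=\ell_Y$ is its length function.

A current is *filling* if it has positive intersection with every nonzero current. Filling currents form an open set. On a compact set of them, $i(\cdot,\delta)$ is uniformly comparable to the length of the closed curve $\delta$ in any fixed metric [Bo2]. A current is determined by its intersection numbers with closed curves [O]. Hence it has a basis of compact neighborhoods, each defined by inequalities on finitely many of these numbers.

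By Thurston's theorem, $(Y,\lambda)\mapsto Gr_\lambda Y$ is a homeomorphism from $T_g\times\mathcal{ML}$ onto the space of projective structures. The holonomy of $Gr_\lambda Y$ is obtained by bending the Fuchsian group of $Y$ along $\lambda$ (see [EM], [D3]). Let $\mathcal X$ be the component of the $\mathrm{PSL}(2,\mathbf C)$-character variety which contains the Fuchsian groups. The holonomy map is a local biholomorphism onto the set of non-elementary points of $\mathcal X$, which is open and dense [GKM].

Fix $X\in T_g$. As the coordinate of a projective structure on $X$ we take $q\in Q(X)$ equal to $-2$ times its Schwarzian derivative relative to the Fuchsian uniformization. Denote its holonomy by $\rho_q$. Let $h(q),v(q)\in\mathcal{ML}$ be the horizontal and vertical foliations of $q$. The map $h$ is a homeomorphism [HM], and $i(h(q),v(q))$ is the $L^1$-norm $\|q\|$.

**Theorem 2.1 (Dumas [D1], [D2]).** *Let $R_n\to\infty$ and $q_n\to q\neq0$, and let $Gr_{\lambda_n}Y_n$ be the structure with coordinate $R_n^2q_n$. Then $\lambda_n/R_n\to h(q)$ and $L_{Y_n}/R_n\to v(q)$.*

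The first limit follows from the main estimate of [D2]. The second is proved in [D1] up to scale. The scale is fixed by Tanigawa's inequality [T, Theorem 3.4], which says that $\ell_{Y_n}(\lambda_n)$ differs by a bounded amount from the extremal length of $\lambda_n$ on $X$.

### 2.2. The earthquake flow

For $\alpha\in\mathcal{ML}$ let $e_\alpha$ be the earthquake vector field on $T_g$, and let $E_{t\alpha}$ be its flow. The field depends continuously on $\alpha$. For a closed curve $\delta$,
$$d\ell_\delta(e_\alpha)=\int_\delta\cos\theta\,d\alpha, \tag{2.1}$$
where $\theta$ is the angle from $\delta$ to the leaves of $\alpha$ ([K1], [K2]). For a simple closed curve $\gamma$, the field $e_\gamma$ is, up to a constant, the Weil–Petersson Hamiltonian field of $\ell_\gamma$ [W].

Put $\hat\lambda=\lambda/\ell_Y(\lambda)$ and $\mathcal P=\{(Y,\lambda):\ell_Y(\lambda)=1\}/\mathrm{Mod}$. Give $(T_g\times\mathcal{ML})/\mathrm{Mod}$ the product of the Weil–Petersson volume $\mu_{WP}$ and the Thurston measure $\mu_{Th}$.

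**Theorem 2.2 (Mirzakhani [M1], [M2]).** *There are a finite constant $V_g$ and a probability measure $\nu$ on $\mathcal P$ such that, for every Borel set $A\subset\mathcal P$, the set*
$$\{(Y,\lambda):\ell_Y(\lambda)\le r,\ (Y,\hat\lambda)\in A\}/\mathrm{Mod}$$
*has volume $V_g\,r^d\,\nu(A)$. The flow $(Y,\lambda)\mapsto(E_{t\lambda}Y,\lambda)$ preserves $\nu$ and is ergodic. Moreover, $\mu_{Th}\{\ell_Y\le1\}$ has a positive lower bound independent of $Y$.*

### 2.3. Linear coordinates near a maximal lamination

We call $\lambda\in\mathcal{ML}$ *maximal* if all its complementary regions are ideal triangles. Such a lamination is minimal. Take a thin train track neighborhood of $\lambda$ in a fixed reference metric. Let $W(\lambda)$ be the $d$-dimensional space of real weights on the track satisfying the switch conditions, and let $W_{\mathbf Z}(\lambda)$ be the integer lattice. These are the spaces of real and integral transverse cocycles of $\lambda$, so they do not depend on the track.

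The following facts are standard (see [PH], [Bo3]).

(a) A conical neighborhood of $\lambda$ in $\mathcal{ML}$ is an open cone in $W(\lambda)$, on which $\mu_{Th}$ is a Lebesgue measure. If $[\alpha]\to[\lambda]$ projectively, the supports converge in the Hausdorff topology.

(b) Let $k$ be a transverse arc with endpoints off $\lambda$. The mass $\alpha(k)$ is an integral linear function of $\alpha$ on a conical neighborhood of $\lambda$. For suitable closed curves $\delta_1,\dots,\delta_d$, the functions $i(\delta_j,\cdot)$ are linear coordinates on such a neighborhood.

(c) On a small convex conical neighborhood of $\lambda$, all the functions $i(\delta,\cdot)$ are convex. Indeed, smoothing the crossings of two geodesic multicurves in the track gives a multicurve whose weights are the sums of theirs.

(d) Two crossing leaves of laminations $\alpha,\alpha'$ near $\lambda$ can be oriented *coherently*, that is, in the same direction along the track. This gives each crossing a sign. The signed intersection number $\omega(\alpha,\alpha')$ is Thurston's nondegenerate antisymmetric bilinear form on $W(\lambda)$.

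Put $\mathbf T(\lambda)=W(\lambda)/2\pi W_{\mathbf Z}(\lambda)$. We call $\lambda$ *generic* if it is maximal and uniquely ergodic, and its coordinates in a basis of $W_{\mathbf Z}(\lambda)$ are rationally independent. Almost every lamination is generic [Ma]. For a generic $\lambda$, every $\alpha\in\mathcal{ML}$ with $i(\alpha,\lambda)=0$ is a multiple of $\lambda$, and the flow $\beta\mapsto\beta+t\lambda$ on $\mathbf T(\lambda)$ is uniquely ergodic.

### 2.4. Bending by a cocycle

For maximal $\lambda$ and $\beta\in\mathbf T(\lambda)$, Bonahon defines a representation $\rho(Y,\lambda,\beta)$ by bending $Y$ along the support of $\lambda$ with angles $\beta$. When $\beta$ is the class of $\lambda$ itself, this is the holonomy of $Gr_\lambda Y$.

**Theorem 2.3 (Bonahon [Bo3], Sözen–Bonahon [SB]).** *The map $(Y,\beta)\mapsto\rho(Y,\lambda,\beta)$ is a diffeomorphism from $T_g\times\mathbf T(\lambda)$ onto an open set $\mathcal R(\lambda)\subset\mathcal X$. Among the representations which realize $\lambda$ by a pleated surface, $\mathcal R(\lambda)$ is the component containing the quasifuchsian groups. If $\sigma\in W(\lambda)$ is the shearing cocycle of $Y$, then $\sigma+\sqrt{-1}\beta$ is a holomorphic coordinate on $\mathcal R(\lambda)$. In the coordinate $\sigma$, the Weil–Petersson form is a fixed multiple of $\omega$.*

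Let $\mathrm{vol}$ be the $\mathrm{Mod}$-invariant volume on $\mathcal X$ defined by Goldman's holomorphic symplectic form. That form extends a multiple of the Weil–Petersson form, so it has constant coefficients in $\sigma+\sqrt{-1}\beta$. There are only finitely many train tracks up to $\mathrm{Mod}$. Therefore
$$\mathrm{vol}\le C_g\,\mu_{WP}\times\mathrm{Haar}\quad\text{on }\mathcal R(\lambda), \tag{2.2}$$
where Haar is the invariant probability measure on $\mathbf T(\lambda)$.

The next lemma says that the holonomy depends continuously on the angles modulo $2\pi$, however large they are.

**Lemma 2.4.** *Let $\lambda$ be maximal. Suppose that $Y_n\to Y$, that $[\lambda_n]\to[\lambda]$ projectively, and that the classes of $\lambda_n$ in $\mathbf T(\lambda)$ converge to $\beta$. Then the holonomy of $Gr_{\lambda_n}Y_n$ converges to $\rho(Y,\lambda,\beta)$. Also, $\rho(Y,\lambda,\beta)$ is jointly continuous on the locus where $\lambda$ is maximal.*

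*Proof.* Fix $\gamma\in\pi_1S$. In the universal cover of $Y$, let $k$ be the segment from a point $o$ off $\lambda$ to $\gamma o$. Bending multiplies the Fuchsian image of $\gamma$ by the ordered product of the rotations $r_l(\theta)$ about the leaves $l$ which cross $k$.

For disjoint geodesics $l_0,\dots,l_p$ crossing $k$ in this order, put $s_j=\theta_0+\dots+\theta_j$. Then
$$\prod_{j=0}^p r_{l_j}(\theta_j)=\prod_{j=0}^{p-1}\big(r_{l_j}(s_j)\,r_{l_{j+1}}(-s_j)\big)\cdot r_{l_p}(s_p).$$
Whatever $s_j$ is, the $j$-th bracket differs from the identity by at most a constant times the distance between $l_j\cap k$ and $l_{j+1}\cap k$. So these products are uniformly bounded. Moreover, a product over leaves crossing a subarc of length $\eta$ is within $O(\eta)$ of the rotation about any one of them through the total angle.

The set $k\cap\lambda$ has length zero. Cover it by finitely many disjoint subarcs $k_j$, with endpoints off $\lambda$ and total length less than $\varepsilon$. Choose a leaf $l_j$ of $\lambda$ through each $k_j$. For large $n$, the product for $(Y_n,\lambda_n)$ is within $O(\varepsilon)$ of $\prod_j r_{l_j}(\lambda_n(k_j))$. By (b), $\lambda_n(k_j)\to\beta(k_j)$ modulo $2\pi$.

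Bonahon's representation is defined as a limit of products of the same kind, so its product is within $O(\varepsilon)$ of $\prod_j r_{l_j}(\beta(k_j))$. This proves the first assertion. The same estimate proves the second. ∎

## 3. Holonomy groups on a fixed Riemann surface

Choose a point $(Y,\lambda)$ according to $\nu$, and bend $Y$ along $\lambda$ by uniformly random angles. The result is a representation defined up to change of marking. For a $\mathrm{Mod}$-invariant Borel set $E\subset\mathcal X$, the probability that it lies in $E$ is
$$m(E)=\int_{\mathcal P}\mathrm{Haar}\{\beta\in\mathbf T(\lambda):\rho(Y,\lambda,\beta)\in E\}\,d\nu(Y,\lambda).$$
Our main result says that large projective structures on any $X$ follow this law.

**Theorem 3.1.** *Let $X\in T_g$, and let $D\subset Q(X)$ be a set of finite positive Lebesgue measure. For every $\mathrm{Mod}$-invariant open set $O\subset\mathcal X$,*
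$$\liminf_{T\to\infty}\frac{\mathrm{Leb}\{q\in TD:\rho_q\in O\}}{\mathrm{Leb}(TD)}\ \ge\ m(O). \tag{3.1}$$
*Moreover, $m(O)>0$ if $O$ is nonempty, and $m$ vanishes on invariant sets of volume zero.*

Passing to complements gives the opposite inequality, with $\limsup$, for invariant closed sets. So the limit exists and equals $m(E)$ whenever $m(\partial E)=0$.

Before the proof, we draw the consequences for $K(X)$. Densities are taken with respect to the sets $TD$, for instance the balls of any norm. Let $QF\subset\mathcal X$ be the quasifuchsian locus, and let $I$ be the set of non-elementary indiscrete representations. Put $\delta_g=m(QF)$ and $\delta'_g=1-m(I)$.

**Corollary 3.2.** *We have $0<\delta_g\le\delta_g'<1$, and the following hold for every $X\in T_g$.*

(i) *The structures with quasifuchsian holonomy have lower density at least $\delta_g$ in $Q(X)$, and $K(X)$ has upper density at most $\delta_g'$.*

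(ii) *Let $V$ be a nonempty, relatively compact open subset of $QF$ whose boundary has volume zero. The structures with holonomy in $\mathrm{Mod}\cdot V$ have a density. It is positive and independent of $X$.*

(iii) *For every $\rho\in\mathcal X$ there are $q_n\in Q(X)$ and $\phi_n\in\mathrm{Mod}$ with $\phi_n\rho_{q_n}\to\rho$.*

*Proof.* The sets $QF$ and $I$ are disjoint, invariant, nonempty and open; for the openness of $I$ see [JK]. This gives the inequalities and (i).

For $\rho\in\overline V$, the translation lengths of $\rho$ are uniformly comparable to lengths in a fixed hyperbolic metric. Hence a compact subset of $\mathcal X$ meets only finitely many translates of $\overline V$. So the boundary of $\mathrm{Mod}\cdot V$ lies in $\mathrm{Mod}\cdot\partial V$, which is null. This proves (ii).

For (iii), apply the theorem to the orbits of small neighborhoods of $\rho$. ∎

*Proof of Theorem 3.1.* If $E$ has volume zero, its preimage in $T_g\times\mathbf T(\lambda)$ is null for each maximal $\lambda$, by Theorem 2.3. So $m(E)=0$ by Fubini's theorem.

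A nonempty open set $O$ contains the holonomy of $Gr_\lambda Y$ for an open set of pairs $(Y,\lambda)$. Thus, for a set of $\lambda$ of positive measure, its preimage in $T_g\times\mathbf T(\lambda)$ is open and nonempty. So $m(O)>0$.

It remains to prove (3.1). Put $T=R^2$, and let $Y_R(q),\lambda_R(q)$ be the Thurston coordinates of $R^2q$. By Vitali's covering theorem, it suffices to take for $D$ a small closed ball around almost any point. We will show that

1. near almost every point, the Thurston coordinates are exponentially close to the real and imaginary parts of a holomorphic map;
2. after a change of marking, rotating $q$ acts as an earthquake and stretching $q$ acts as bending;
3. the pairs $(Y_R(q),\hat\lambda_R(q))$ become equidistributed in $\mathcal P$;
4. the bending angles become equidistributed in the torus.

Below, $c$ and $C$ denote positive constants independent of $R$, which may change from line to line.

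**Proof of (1).** Almost every $q_0\in Q(X)$ has simple zeros and no horizontal saddle connection. Fix such a $q_0$. Then $\lambda_0=h(q_0)$ is maximal. Put $v_0=v(q_0)$, and fix a norm $|\cdot|$ on $W(\lambda_0)$.

**Lemma 3.3.** *There are a compact neighborhood $\mathcal V$ of $v_0$ in the space of currents, and an open convex cone $\mathcal N\subset W(\lambda_0)$ containing $\lambda_0$, with the following property. If $L_Y\in R\mathcal V$, then any two crossing leaves of laminations in $\mathcal N$, oriented coherently, meet in $Y$ at an angle at most $Ce^{-cR}$.*

*Proof.* Since $\lambda_0$ is minimal and $i(\lambda_0,v_0)>0$, every leaf of $\lambda_0$ crosses $v_0$. So for each leaf $l$ in the universal cover there are disjoint open arcs $I^-,J,I^+,J'$ at infinity, in this cyclic order, with $l\in I^-\times I^+$ and $v_0(J\times J')>0$. By compactness, finitely many such quadruples suffice up to deck transformations. If $\mathcal V$ is small, then $L_Y(J\times J')\ge cR$ for all of them.

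If $\mathcal N$ is narrow, two crossing leaves are close to a single leaf of $\lambda_0$, by (a). Hence they lie in one box $I^-\times I^+$. Let $\theta$ be their angle in $Y$. The arcs $J,J'$ lie in the two opposite sectors of angle $\pi-\theta$. The geodesics joining these sectors have Liouville measure $-2\log\sin(\theta/2)$, which is therefore at least $cR$. ∎

The current $v_0+\lambda_0$ is filling. Shrinking $\mathcal V$ and $\mathcal N$, we may assume the following.

- Property (c) holds on $\mathcal N$, and $\mathcal V$ is defined by inequalities on finitely many intersection numbers.
- For a closed ball $\mathcal N_1\subset\mathcal N$ around $\lambda_0$, the compact set $\mathcal V+\mathcal N_1$ consists of filling currents.
- For $\alpha\in\mathcal N$ and $L_Y\in R\mathcal V$,
$$cR|\alpha|\le\ell_Y(\alpha)\le CR|\alpha|. \tag{3.2}$$

Choose simple closed curves $\gamma_1,\dots,\gamma_d\in\mathcal N$ which form a basis of $W(\lambda_0)$. Define
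$$\Lambda(Y)=(\ell_Y(\gamma_j))_j,\qquad \Theta(\alpha)=(\omega(\gamma_j,\alpha))_j,\qquad A=(\omega(\gamma_j,\gamma_k))_{j,k}.$$
The map $\Theta$ is a linear isomorphism onto $\mathbf R^d$, and the matrix $A$ is invertible and antisymmetric. By (2.1) and Lemma 3.3,
$$d\Lambda(e_\alpha)=\Theta(\alpha)+O(e^{-cR}|\alpha|)\qquad(\alpha\in\mathcal N,\ L_Y\in R\mathcal V). \tag{3.3}$$
We fix the sign of $\omega$ and the direction of earthquakes so that the signs here and in the next lemma are as written.

**Lemma 3.4.** *Let $L_Y\in R\mathcal V$, and let $\lambda\in\mathcal N$ with $|\lambda|\le CR$. For large $R$, the holonomy of $\gamma_j$ in $Gr_\lambda Y$ is loxodromic. Its complex length, modulo $2\pi\sqrt{-1}$, is*
$$\ell_Y(\gamma_j)+\sqrt{-1}\,\omega(\gamma_j,\lambda)+O(e^{-cR}).$$

*Proof.* Normalize the axis of $\gamma_j$ to have endpoints $0$ and $\infty$. Cut one period into $p=O(R)$ segments of equal length $u\in[1/2,1]$. The bent holonomy is then a product $M_1\cdots M_p$. Here $M_k$ is the bending along the $k$-th segment, moved back to the first segment, multiplied by the translation of length $u$.

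By Lemma 3.3, the leaves concerned are within $O(e^{-cR})$ of the axis. Their total mass is $O(R)$. Hence
$$M_k=\mathrm{diag}(e^{z_k/2},e^{-z_k/2})+O(Re^{-cR}),$$
where $\operatorname{Re}z_k=u$ and $\operatorname{Im}z_k$ is the signed mass of the segment.

Each $M_k$ preserves the cone $\{|x_2|\le|x_1|\}\subset\mathbf C^2$, and on this cone it multiplies $x_1$ by $e^{z_k/2}(1+O(Re^{-cR}))$. The product has an eigenvector in the cone. Its eigenvalue is $e^{\sum z_k/2}(1+O(R^2e^{-cR}))$. ∎

Let $U'$ be a small closed ball around $q_0$. By Theorem 2.1, Lemma 3.4 applies to $Y_R(q),\lambda_R(q)$ for all $q\in U'$ once $R$ is large. These coordinates are continuous in $q$, and complex lengths are holomorphic in $q$. Dividing the appropriate branches by $R$, we obtain a holomorphic map $w_R:U'\to\mathbf C^d$ with
$$R\,w_R(q)=\Lambda(Y_R(q))+\sqrt{-1}\,\Theta(\lambda_R(q))+O(e^{-cR}). \tag{3.4}$$
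By Theorem 2.1, $w_R$ converges uniformly to
$$w=a+\sqrt{-1}\,b,\qquad a(q)=(i(v(q),\gamma_j))_j,\qquad b(q)=\Theta(h(q)).$$
So $w$ is holomorphic, and the derivatives also converge in the interior of $U'$. Since $w(t^2q)=t\,w(q)$ for real $t$ near $1$, we have
$$dw_q(q)=\tfrac12\,w(q). \tag{3.5}$$

The map $b$ is real analytic and injective, so $db$ is invertible almost everywhere. The same holds for $da$, because $da(\xi)=db(\sqrt{-1}\xi)$.

**Lemma 3.5.** *There is $\varepsilon>0$ such that, for large $R$, the map $\Lambda$ has a smooth right inverse $\Psi_R$ on the ball of radius $\varepsilon R$ about $\Lambda(Y_R(q_0))$, with the following properties.*

- *The image of $\Psi_R$ lies in $\{L_Y\in R\mathcal V\}$.*
- *The measure $\Psi_R^*\mu_{WP}$ is comparable to Lebesgue measure, uniformly in $R$.*
- *If $U'$ is small enough, then $Y_R(q)=\Psi_R(\Lambda(Y_R(q)))$ for all $q\in U'$.*

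*Proof.* By (3.3), $\Lambda$ is a local diffeomorphism wherever $L_Y\in R\mathcal V$. A path in $\mathbf R^d$ with velocity $u$ lifts to a solution of
$$\dot Y=\sum_j x_je_{\gamma_j},\qquad x=(A+O(e^{-cR}))^{-1}u. \tag{3.6}$$
By (2.1), along the lift of a path of length at most $\varepsilon R$, each $\ell_Y(\delta)/R$ changes by at most $C\varepsilon\max_ji(\delta,\gamma_j)$. For small $\varepsilon$, a lift starting at $Y_R(q_0)$ therefore stays in the compact set $\{L_Y\in R\mathcal V\}$. Lifting radii defines $\Psi_R$.

By Wolpert's duality, the matrix of Poisson brackets of the functions $\ell_{\gamma_j}$ is a fixed multiple of $A+O(e^{-cR})$. This gives the statement on volume. The last assertion follows from Theorem 2.1 and the uniqueness of lifts. ∎

Now take a closed ball $U$ in the interior of $U'$ on which $da$ is invertible and nearly constant. Almost every point of $Q(X)$ lies in arbitrarily small balls of this kind, for some choice of $q_0$. We will prove (3.1) for $D=U$.

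Define
$$Y_R^\circ(q)=\Psi_R(R\operatorname{Re}w_R(q)).$$
If $q$ is uniformly distributed in $U$, then
$$\text{the law of }Y^\circ_R(q)\text{ is at most }CR^{-d}\mu_{WP}. \tag{3.7}$$

**Proof of (2).** For $t\in\mathbf C$ put
$$q^t=\exp\Big(\frac{2t}{R^2\|q\|}\Big)\,q.$$
As $R\to\infty$, this map tends to the identity in Lipschitz norm on $U'$, uniformly for bounded $t$. So it changes the uniform probability measure on $U$ by $o(1)$ in total variation.

**Lemma 3.6.** *Let $R_n\to\infty$ and $q_n\to q$ in $U$, and put $Y_n^\circ=Y^\circ_{R_n}(q_n)$. Suppose there are $\phi_n\in\mathrm{Mod}$ and $\alpha_n\in\mathcal N$ such that*
$$\phi_n(Y_n^\circ,\hat\alpha_n)\to(Y_*,\lambda_*)$$
*with $\lambda_*$ generic. Let $(Y_n^t,\lambda_n^t)$ be the Thurston coordinates of $R_n^2q_n^t$. Then*

(i) *$\phi_n(Y_n^t,\hat\lambda_n^t)\to(E_{-(\operatorname{Im}t)\lambda_*}Y_*,\ \lambda_*)$ for every $t\in\mathbf C$;*

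(ii) *$\phi_n\lambda_n^t-\phi_n\lambda_n^0\to t\lambda_*$ in $W(\lambda_*)$ for every real $t$.*

*Proof.* We write $R=R_n$, $a=a(q)$ and $b=b(q)$.

Take any $\alpha_n'\in\mathcal N$, and normalize it to have length one on $Y_n^\circ$. By (3.2), $i(\hat\alpha_n,\hat\alpha_n')=O(R^{-2})$. Every limit of $\phi_n\hat\alpha_n'$ has length one on $Y_*$ and does not cross $\lambda_*$. Since $\lambda_*$ is generic,
$$\phi_n\hat\alpha_n'\to\lambda_*. \tag{3.8}$$
In particular, $\phi_n\gamma_j/R\to a_j\lambda_*$.

Put $y_n=\Lambda(Y_n^\circ)$, and suppose that $R(y_n'-y_n)\to u$. The image under $\Psi_R$ of the segment from $y_n$ to $y_n'$ solves (3.6). After applying $\phi_n$, that equation converges to
$$\dot Y=\kappa(u)\,e_{\lambda_*},\qquad \kappa(u)=\langle A^{-1}u,a\rangle,$$
where $\langle\ ,\ \rangle$ is the standard inner product. Therefore
$$\phi_n\Psi_R(y_n')\to E_{\kappa(u)\lambda_*}Y_*. \tag{3.9}$$
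Taking $u=0$ and using (3.4), we get $\phi_nY_n^0\to Y_*$.

We need two values of $\kappa$. Since $A$ is antisymmetric, $\kappa(a)=0$. Next, $\ell_{Y_n^0}(h(q))/R\to\|q\|$ by Theorem 2.1, so (3.8) gives $\phi_nh(q)/R\to\|q\|\lambda_*$. By (3.3), at the point $Y_n^0$ we have $e_{h(q)}=\sum x_je_{\gamma_j}$ with $x\to A^{-1}b$. Dividing by $R$, applying $\phi_n$ and passing to the limit, we find $\kappa(b)=\|q\|$.

By (3.4), (3.5) and the convergence of $dw_R$,
$$R\big(\Lambda(Y_n^t)-y_n\big)\to\frac{\operatorname{Re}(t\,w(q))}{\|q\|},\qquad R\,\Theta(\lambda_n^t-\lambda_n^0)\to\frac{\operatorname{Im}(t\,w(q))}{\|q\|}. \tag{3.10}$$
The value of $\kappa$ on the first limit is $-\operatorname{Im}t$. So (i) follows from (3.8) and (3.9), since an earthquake along $\lambda_*$ preserves the length of $\lambda_*$.

Now let $t$ be real. As $\lambda_n^0/R\to h(q)$, the second limit in (3.10) says that
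$$\lambda_n^t=\Big(1+\frac t{R^2\|q\|}\Big)\lambda_n^0+o(1/R)\quad\text{in }W(\lambda_0).$$
We check that $\phi_n$ magnifies the error by at most a factor $CR$.

Let $\delta_1,\dots,\delta_d$ give linear coordinates near $\lambda_*$, as in (b). Since $\phi_nY_n^0$ converges, for $\alpha\in\mathcal N$ we have
$$0\le i(\delta_j,\phi_n\alpha)\le C\ell_{Y_n^0}(\alpha)\le CR|\alpha|.$$
The function $\alpha\mapsto i(\delta_j,\phi_n\alpha)=i(\phi_n^{-1}\delta_j,\alpha)$ is homogeneous, and it is convex on $\mathcal N$ by (c). It is therefore $CR$-Lipschitz on a smaller cone around $h(U)$. Hence
$$\phi_n\lambda_n^t-\phi_n\lambda_n^0=\frac{t}{R^2\|q\|}\,\phi_n\lambda_n^0+o(1)\quad\text{in }W(\lambda_*).$$
Finally, $\ell_{Y_n^0}(\lambda_n^0)/R^2\to\|q\|$, so the right side tends to $t\lambda_*$. ∎

*Remark.* Lemma 3.6 concerns displacements of bounded size in $Q(X)$, at a point of norm about $R^2$. On this scale the radial direction is pure bending. This is why the holonomy can return close to the Fuchsian locus with positive frequency, although the Fuchsian points themselves are sparse.

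**Proof of (3).** We follow the scheme that Mirzakhani used for horospheres [M3]: a limit measure is shown to be absolutely continuous and earthquake invariant.

Choose $q\in U$ and $\alpha\in\mathcal N_1$ uniformly and independently. Let $p_R\in\mathcal P$ be the class of $(Y_R^\circ(q),\hat\alpha)$. The pair $(Y^\circ_R(q),\alpha)$ lies in the set
$$Z_R=\{(Y,\alpha):L_Y\in R\mathcal V,\ \alpha\in\mathcal N_1\}.$$

Suppose that $\phi\in\mathrm{Mod}$ sends a point of $Z_R$ into $Z_R$. Then it sends the current $L_Y/R+\alpha$ from $\mathcal V+\mathcal N_1$ into the same compact set of filling currents. So $\phi$ distorts the lengths of all closed curves by a bounded factor, and it belongs to a finite set independent of $R$. Thus $Z_R$ projects to $(T_g\times\mathcal{ML})/\mathrm{Mod}$ with bounded multiplicity.

On $Z_R$ we also have $\ell_Y(\alpha)\le CR$. Together with (3.7) and Theorem 2.2, this shows that
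$$\text{the law of }p_R\text{ is at most }C\nu.$$
In particular, these laws are tight.

Let $R_n\to\infty$ be any sequence. After passing to a subsequence, Skorokhod's theorem provides random variables $(q_n,p_n)$, distributed as $(q,p_{R_n})$, which converge almost surely. Let $p_*=(Y_*,\lambda_*)$ be the limit of $p_n$. Its law is at most $C\nu$, so $\lambda_*$ is almost surely generic. Thus Lemma 3.6 applies almost surely.

For real $s$, the laws of $q_n$ and $q_n^{-\sqrt{-1}s}$ differ by $o(1)$ in total variation. By part (i) of the lemma, $(Y_*,\lambda_*)$ and $(E_{s\lambda_*}Y_*,\lambda_*)$ have the same law. This law is absolutely continuous with respect to the ergodic measure $\nu$. Hence it equals $\nu$.

**Proof of (4).** We keep these random variables. Let $\rho_n^t$ be the holonomy of $R_n^2q_n^t$, and for a positive integer $N$ put
$$f_{n,N}=\frac1N\int_0^N\mathbf 1_O(\rho_n^t)\,dt.$$
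For fixed $N$, the expectation of $f_{n,N}$ differs by $o(1)$ from the probability that $\rho_n^0\in O$. That probability is the ratio in (3.1) for $D=U$ and $T=R_n^2$.

Fix a sample to which Lemma 3.6 applies. Take a subsequence which realizes $\liminf_nf_{n,N}$, and along which $\phi_n\lambda_n^0$ converges to some $\beta$ in the compact torus $\mathbf T(\lambda_*)$. By Lemmas 3.6 and 2.4,
$$\phi_n\rho_n^t\to\rho(Y_*,\lambda_*,\beta+t\lambda_*)\qquad\text{for every real }t.$$
Since $O$ is open and invariant, Fatou's lemma gives
$$\liminf_nf_{n,N}\ \ge\ \inf_{\beta}\ \frac1N\int_0^N\mathbf 1_O\big(\rho(Y_*,\lambda_*,\beta+t\lambda_*)\big)\,dt.$$

The linear flow in the direction $\lambda_*$ is uniquely ergodic, so time averages of continuous functions converge uniformly. Approximating the indicator function from below, we obtain
$$\liminf_{N}\,\liminf_nf_{n,N}\ \ge\ \mathrm{Haar}\{\beta:\rho(Y_*,\lambda_*,\beta)\in O\}.$$
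By (3), the expectation of the right side is $m(O)$. Two more applications of Fatou's lemma give (3.1) along our subsequence. The sequence $R_n$ was arbitrary, so Theorem 3.1 is proved. ∎

## 4. Degenerate groups

Consider a discrete faithful representation in $\mathcal X$ without parabolics. By Bonahon's theorem [Bo1], each of the two ends of its quotient manifold is either convex cocompact or degenerate. The representation is quasifuchsian, *singly degenerate* or *doubly degenerate* according as zero, one or two ends are degenerate.

**Theorem 4.1.** *The singly degenerate representations form a set of volume zero in $\mathcal X$.*

**Corollary 4.2.** *For almost every $X\in T_g$, the boundary of the Bers slice in $Q(X)$ has Lebesgue measure zero. Moreover, $\delta_g'-\delta_g$ is the $m$-measure of the set of doubly degenerate representations.*

*Proof of Corollary 4.2.* The representations which are not faithful, or which have a parabolic, lie in countably many proper subvarieties $\operatorname{tr}^2\rho(\gamma)=4$. They form a null set.

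Every point of a Bers boundary either has a parabolic or is singly degenerate. The holonomy map is a local biholomorphism, so the union of all Bers boundaries is null in the bundle of quadratic differentials. The first assertion follows from Fubini's theorem. The second follows because $m$ vanishes on invariant null sets. ∎

*Proof of Theorem 4.1.* For a discrete faithful $\rho$ and a maximal $\lambda$ with $\rho=\rho(Y,\lambda,\beta)$, put $\ell_\rho(\lambda)=\ell_Y(\lambda)$. Define
$$B(\rho)=\mu_{Th}\{\lambda\text{ maximal}:\rho\in\mathcal R(\lambda),\ \ell_\rho(\lambda)\le1\}.$$
Let $\mathcal K\subset T_g$ be compact, and let $F$ be the set of singly degenerate representations whose conformal boundary lies in $\mathcal K$. It suffices to prove $\mathrm{vol}(F)=0$, since the opposite orientation is handled by complex conjugation. We show that

1. $\int_FB\,d\mathrm{vol}<\infty$;
2. $B=\infty$ everywhere on $F$.

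*Proof of (1).* The conformal boundary is equivariant, and $\mathrm{Mod}$ acts properly on $T_g$. Hence $\sum_{\phi\in\mathrm{Mod}}\mathbf 1_F(\phi\rho)$ is bounded, say by $C$. By Fubini's theorem and (2.2),
$$\int_FB\,d\mathrm{vol}\le C_g\int_{\ell_Y(\lambda)\le1}\int_{\mathbf T(\lambda)}\mathbf 1_F(\rho(Y,\lambda,\beta))\,d\beta\,d\mu_{WP}\,d\mu_{Th}.$$
Folding this integral over $(T_g\times\mathcal{ML})/\mathrm{Mod}$ bounds it by $C_gCV_g$, which is finite.

*Proof of (2).* Let $\rho\in F$. Every maximal lamination whose support is not the ending lamination is realized by a pleated surface ([Th], [Bo1]). Since $\rho$ is a limit of quasifuchsian representations [BCM], it lies in $\mathcal R(\lambda)$ for almost every $\lambda$.

The degenerate end contains a sequence of distinct simple closed curves $\gamma_n$ of bounded length. Realize each $\gamma_n$ by a pleated surface with hyperbolic metric $Y_n$, so that $\ell_{Y_n}(\gamma_n)$ is bounded. Pleated surfaces do not increase lengths, and the length function is continuous on realized laminations [Br]. Hence $\ell_\rho\le\ell_{Y_n}$ almost everywhere. Putting $B_n=\{\ell_{Y_n}\le1\}$, we get
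$$B(\rho)\ge\mu_{Th}\Big(\bigcup_nB_n\Big).$$

Pass to a subsequence along which $\gamma_n$ converges projectively to some $\eta\in\mathcal{ML}$. The curves are distinct, so $i(\lambda,\gamma_n)\to\infty$ whenever $i(\lambda,\eta)>0$. This holds for almost every $\lambda$. By the collar lemma, $i(\lambda,\gamma_n)\le C\ell_{Y_n}(\lambda)$. Therefore almost every $\lambda$ belongs to only finitely many $B_n$.

On the other hand, the measures of the sets $B_n$ have a positive lower bound, by Theorem 2.2. If their union had finite measure, a set of positive measure would belong to infinitely many of them. Thus $B(\rho)=\infty$. ∎

*Remark 1 (an analogy).* For a volume preserving Hénon map, almost every point with bounded forward orbit also has bounded backward orbit [FM]. Theorem 4.1 is the corresponding statement for surface groups, with the two ends of the manifold in place of the two directions of time.

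*Remark 2 (what remains open).* The proof uses the conformal boundary to fix a marking, so it says nothing about doubly degenerate groups. If they also form a null set, then Corollaries 3.2 and 4.2 show that $K(X)$ has density exactly $\delta_g$ for every $X$. We have not proved this, nor that the first assertion of Corollary 4.2 holds for every $X$.
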